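\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Ab}{\mathbf A}
\newcommand{\Bb}{\mathbf B}
\newcommand{\Db}{\mathbf D}
\newcommand{\nd}[1]{\|#1\|}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Horizontal Maximal Functions\\ on Nilpotent Lie Groups of Arbitrary Step}
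\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the maximal function over the dilates of a convex hypersurface in the first layer of a stratified group of arbitrary step. If this layer has dimension at least four, we prove that for an open dense set of surfaces it is bounded on $L^p$ for all $p\geq2$ and for some $p<2$. No exponent below $2$ works in every step. The round sphere is an exception: in large step its maximal function is unbounded on $L^2$.
\end{abstract}

\paragraph{Key words.}
spherical means, maximal functions, stratified groups, positive commutators, o-minimal structures.

\section{Introduction}

We first review what is known about maximal averages over dilates of a surface in a nilpotent group, and state two theorems. The objects involved are defined in Section~\ref{sec_def}. In Section~\ref{sec_Lp} the maximal inequality is derived from a space-time $L^2$-estimate. That estimate is proved in Section~\ref{sec_L2}, with three tools described in Section~\ref{sec_tools}. The counterexamples are in Section~\ref{sec_counter}.

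\subsection{Earlier results}

\paragraph{Euclidean space.}
The spherical maximal function is bounded on $L^p(\Rb^d)$ exactly when $p>d/(d-1)$. This is due to Stein \cite{stein} for $d\geq3$ and to Bourgain \cite{bourgain} for $d=2$.

\paragraph{Heisenberg groups.}
Cowling \cite{cowling} treated the Kor\'anyi spheres. Nevo and Thangavelu \cite{nevo} introduced the averages over horizontal spheres, that is, spheres of the first layer. Their sharp range on $\Hb^n$, $n\geq2$, was found by M\"uller and Seeger \cite{muller_seeger} and by Narayanan and Thangavelu \cite{narayanan}. The case of $\Hb^1$ was settled very recently by Li, Song, Wang and Wang \cite{li}.

\paragraph{Two-step groups.}
M\"uller and Seeger needed a non-degenerate group law. Fischer \cite{fischer} obtained bounds for the Kor\'anyi spheres of the free two-step groups, which are degenerate. For horizontal surfaces, after a partial result of Liu and Yan \cite{liu_yan}, Ryu and Seeger \cite{ryu_seeger} proved the sharp range $p>d/(d-1)$ on all two-step groups whose first layer has dimension $d\geq3$. Their theorem covers every smooth convex surface with non-vanishing curvature that encloses the origin.

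\paragraph{Higher step.}
Ryu and Seeger list groups of higher step as an open problem. Govindan Sheri, Hickman and Wright \cite{lacunary} proved that the lacunary maximal function is bounded in every step. For the full horizontal maximal function on the free groups of step three or more, we know of no published bound, for any surface and any $p<\infty$.

\subsection{Main results}

Let $\Cc$ be the set of smooth convex hypersurfaces of $\Rb^d$ that enclose the origin and have non-vanishing Gaussian curvature. We describe such a surface by a function $\rho\in C^\infty(\Sb^{d-1})$, and write $\Ac_\rho$ for its horizontal maximal function. Let $N_{d,m}$ be the free nilpotent group of step $m$ with $d$ generators. Precise definitions are in Section~\ref{sec_def}.

\begin{thm}\label{mainthm}
Let $d\geq4$ and $m\geq1$. There exist $p_0<2$ and an open dense subset $\Uc$ of $\Cc$ with the following property. For $\rho\in\Uc$ and $p_0<p\leq\infty$, the maximal function $\Ac_\rho$ is bounded on $L^p(G)$ for every stratified group $G$ of step at most $m$ with first layer $\Rb^d$.

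Moreover there is an integer $k$ such that $\Uc$ is open in the $C^k$ topology and, for each $\rho\in\Cc$, we have $\rho+P\in\Uc$ for almost every polynomial $P$ of degree at most $k$ with $\rho+P\in\Cc$.
\end{thm}

As usual, it follows that the averages of $f\in L^p(G)$, $p>p_0$, converge to $f$ almost everywhere as the radius tends to $0$. By Baire's theorem, a residual set of surfaces satisfies the maximal inequality for all $p\geq2$ in all steps at once. The next theorem shows that this range cannot be enlarged, and that some surfaces must be excluded.

\begin{thm}\label{thm_counter}
Let $d\geq2$.
\begin{itemize}
\item[a)] If $m\geq600$, the maximal function over the round horizontal spheres is unbounded on $L^2(N_{d,m})$.
\item[b)] For every $\rho\in\Cc$ and $p<2$, $\Ac_\rho$ is unbounded on $L^p(N_{d,m})$ for all large $m$.
\end{itemize}
\end{thm}

In step at most two the round sphere is bounded on $L^2$ as soon as $d\geq3$. By a), in large step this fails in every dimension. We do not settle the round sphere for $2<p<\infty$, nor Theorem~\ref{mainthm} for $d\leq3$. The set $\Uc$ is not explicit, and $p_0$ is not sharp for a fixed $m$.

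As in Stein's proof, we need the averages to have more than half a derivative in the radius, in $L^2$. We obtain this in three steps.
\begin{itemize}
\item[(i)] Averaging along one curve of the surface gives every order of smoothness below one half. This is a noncommutative velocity averaging lemma (compare \cite{glps}). Its proof combines positive commutators, as in \cite{kato,jabin}, with the two-parameter scaling of a pair of vector fields, as in \cite{seeger,tao_wright}.
\item[(ii)] Perturbing the surface by a random polynomial in two further directions gives a small extra power, by the moment method.
\item[(iii)] The theorem of Comte, Lion and Rolin \cite{clr} on subanalytic integrals shows that the jets of surfaces for which (ii) fails form a closed set of high codimension.
\end{itemize}

\section{Definitions and Notations}\label{sec_def}

We write $a\lesssim b$ for $a\leq Cb$, where $C$ does not depend on the functions or on the frequency parameters. An operator is $O(a)$ if its norm is $\lesssim a$.

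\subsection{Free nilpotent groups}

Let $N=N_{d,m}$, identified with its Lie algebra by the exponential map (see \cite{folland_stein}). We denote the generators by $X_1,\dots,X_d$, and put $X_v=\sum v_jX_j$ for $v\in\Rb^d$. The dilations are written $r.x$, the homogeneous dimension $Q$, and a homogeneous norm $|x|$. The first-layer component of $x$ is $\underline x\in\Rb^d$, and $\Bc$ is the unit cube of $N$. For a function $\varphi$ on $N$ we put $\varphi_\Lambda(x)=\Lambda^Q\varphi(\Lambda.x)$.

The group acts on $\Hc=L^2(N)$ by $R(x)f(y)=f(yx)$. We put $R(\varphi)=\int\varphi(x)R(x)dx$. An element $A$ of the Lie algebra acts as a left-invariant vector field, and $e^A=R(\exp A)$. The corresponding right-invariant field is $\tilde A$.

Let $\Lc=-\sum X_j^2$, and let $E_j$, $j\in\mathbb Z$, be the spectral projection of $\Lc^{1/2}$ on $[2^j,2^{j+1})$. For $\varphi\in C_c^\infty(N)$,
\begin{equation}\label{eq_Ej}
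\nd{(R(x)-1)E_j}\lesssim|x|2^j,\qquad \nd{R(\varphi_\Lambda)E_j}\lesssim\Lambda^24^{-j}.
\end{equation}
The first bound holds because $x$ is a product of boundedly many elements $\exp X_v$ with $|v|\lesssim|x|$. The second holds because $R(\varphi_\Lambda)\Lc=O(\Lambda^2)$.

Suppose that an operator $W$, possibly vector-valued, commutes with left translations and enlarges supports by a bounded distance. Covering $N$ by translates of $\Bc$ with bounded overlap gives
\begin{equation}\label{eq_local}
\nd{W}\lesssim\nd{W1_\Bc}.
\end{equation}

\subsection{Surfaces and averages}

For $\rho\in C^\infty(\Sb^{d-1})$ we put $|v|_\rho=|v|e^{\rho(v/|v|)}$. Then $\Cc$ is the open set of those $\rho$ for which $\{|v|_\rho=1\}$ has non-vanishing Gaussian curvature. Equivalently, $s\mapsto|O(s,1)|_\rho$ has a non-degenerate Hessian on $\Rb^{d-1}$ for each $O\in SO(d)$. We define
$$
A_tf(x)=\int_{\Sb^{d-1}}f\big(x\exp(tX_\theta/|\theta|_\rho)\big)\,d\theta,
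\qquad \Ac_\rho f=\sup_{t>0}|A_tf| ,
$$
where $d\theta$ is the uniform probability. Surface measure would give an equivalent maximal inequality. By invariance of $d\theta$ under rotations, for $0<\sigma\leq1$,
\begin{equation}\label{eq_caps}
A_t=c_\sigma\int_{SO(d)}\int_{|s|\leq\sigma}e^{tX_{O(s,1)}/|O(s,1)|_\rho}\,ds\,dO,
\qquad c_\sigma\lesssim\sigma^{1-d}.
\end{equation}
Each rotation $O$ extends to an automorphism of $N$ which preserves the Haar measure and $\Lc$.

\subsection{Transference}\label{subsec_transf}

The same formula defines $\Ac_\rho$ for any measure-preserving action of $N$. Since $N$ is amenable, an $L^p(N)$-inequality for $\Ac_\rho$ implies the same inequality for every such action \cite{calderon,coifman_weiss}. Likewise, for a finite measure $\mu$ on a nilpotent group and a unitary representation $\pi$, we have $\nd{\pi(\mu)}\leq\nd{R(\mu)}$. The groups $G$ of Theorem~\ref{mainthm} are quotients of $N$, so it suffices to prove that theorem for $G=N$.

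\subsection{The $L^2$-estimate}

Fix a piecewise linear continuous function $\chi$, equal to $1$ on $[1,2]$ and supported in $[1/2,3]$. We define
$$\Ab:\Hc\to L^2(\Rb;\Hc),\qquad \Ab f(t)=\chi(t)A_tf .$$
Let $\omega=1_{[0,1]}-1_{[-1,0]}$ and $\omega_T(t)=T\omega(Tt)$, so that $|\hat\omega(\tau)|=2(1-\cos\tau)/|\tau|$. Fix a smooth $\phi$ supported in $\{1/2\leq|\tau|\leq2\}$ whose dyadic dilates sum to $1$. We put $\phi_T=\phi(D_t/T)$, where $D_t=-i\partial_t$.

The following theorem and lemma are proved in Section~\ref{sec_L2}.

\begin{thm}\label{thm_L2}
Let $d\geq4$. There exist $c>0$, an integer $k$, and a set $\Uc\subset\Cc$ with the openness and density properties of Theorem~\ref{mainthm}, such that for each $\rho\in\Uc$,
\begin{equation}\label{eq_L2}
\nd{\omega_T*\Ab}\lesssim T^{-\frac12-c},\qquad T\geq1 .
\end{equation}
\end{thm}

We write $\nd{b}_{BV}$ for the sum of the $L^1$ norm and the total variation of a function $b$ on $\Rb$.

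\begin{lem}\label{lem_smooth}
If $\nd{b(s,\cdot)}_{BV}\leq1$ for $|s|\leq1$, then for $j\geq0$,
$$
\Big\|\int_{|s|\leq1}\int b(s,r)\,e^{rX_{(s,1)}}\,dr\,ds\;E_j\Big\|\lesssim2^{-j/6}.
$$
\end{lem}

With (\ref{eq_caps}), this gives for any kernel $\kappa$ on $\Rb$ and any $t$,
\begin{equation}\label{eq_smooth}
\nd{(\kappa*\Ab)(t)E_j}\lesssim2^{-j/6}\nd{\kappa(t-\cdot)\chi}_{BV},\qquad j\geq0 .
\end{equation}

\section{Proof of the $L^p$-inequalities}\label{sec_Lp}

Theorem~\ref{mainthm} follows from Theorem~\ref{thm_L2} and the next statement. The summation over scales is of the same kind as in \cite{muller_seeger}.

\begin{thm}\label{thm_Lp}
If (\ref{eq_L2}) holds with $0<c\leq1/2$, then $\Ac_\rho$ is bounded on $L^p(N)$ for $p>(2+2c)/(1+2c)$.
\end{thm}

\subsection{Decomposition}

For $i\in\mathbb Z$, let $\Ab^{(i)}f(t)=\chi(t)A_{2^it}f$. For $T=1,2,4,\dots$ let
$$\Ac^Tf=\sup_i\sup_t|\phi_T\Ab^{(i)}f(t)| ,$$
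and define $\Ac^{\rm low}$ in the same way with $1-\sum_T\phi_T$ in place of $\phi_T$. Then $\Ac_\rho f\leq\Ac^{\rm low}f+\sum_T\Ac^Tf$ for $f\in C_c^\infty(N)$. The function
$$
\Mc f(x)=\int_{\Sb^{d-1}}\sup_{r>0}\frac1r\int_0^r|f(x\exp r'X_\theta)|\,dr'd\theta
$$
satisfies $L^q$-inequalities for all $q>1$, by the one-dimensional maximal theorem. We have $\Ac^{\rm low}f\lesssim\Mc f$, $\Ac^Tf\lesssim T\Mc f$ and $\Ac^Tf\lesssim\nd{f}_\infty$.

\subsection{The case $p=2$, and interpolation}

Fix $\psi\in C_c^\infty(N)$ with integral $1$, and let $\Bb f=\phi_T[\Ab f-\chi R(\psi)f]$. We claim that
$$
\nd{\Bb E_j}\lesssim\min\big(T^{-\frac12-c},\,T2^{-|j|/6}\big).
$$
The first bound follows from (\ref{eq_L2}), because $\hat\omega$ does not vanish on $\supp\phi$ and $\nd{\phi_T\chi}_2\lesssim T^{-1}$. The second follows from (\ref{eq_Ej}) when $j\leq0$, and from (\ref{eq_Ej}) and (\ref{eq_smooth}) when $j\geq0$.

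The dilate $\Bb^{(i)}$ of $\Bb$ satisfies $\nd{\Bb^{(i)}E_j}=\nd{\Bb E_{i+j}}$. By Young's inequality,
$$
\Big(\sum_i\nd{\Bb^{(i)}f}^2\Big)^{\frac12}\leq\sum_j\nd{\Bb E_j}\,\nd f\lesssim T^{-\frac12-c}\log(2T)\nd f .
$$
Bernstein's inequality bounds the supremum in $t$ by $CT^{1/2}$ times the $L^2$ norm in $t$. Since $\nd{\phi_T\chi}_\infty\lesssim T^{-1}$, the subtracted terms are bounded by $CT^{-1}$ times the Hardy--Littlewood maximal function of $f$. Hence
$$\nd{\Ac^Tf}_2\lesssim T^{-c}\log(2T)\nd f_2 .$$
Interpolating with the $L^\infty$ bound, or with the $L^q$ bound for $q$ close to $1$, we get a summable series in the stated range of $p$. This proves Theorem~\ref{thm_Lp}.

\section{Three Tools}\label{sec_tools}

Proposition~\ref{prop_comm} and Lemmas~\ref{lem_random} and~\ref{lem_tame} below are proved in Subsection~\ref{subsec_technical}.

\subsection{A commutator estimate}

For a skew-adjoint operator $A$ we put $\nd u_A^2=\nd u^2+\nd{Au}^2$.

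\begin{prop}\label{prop_comm}
Let $D,H$ be elements of a nilpotent Lie algebra, acting in a unitary representation of the corresponding group, and let $Y=[D,H]$. For $0<\alpha<1/2$ and $h>0$,
$$
|\ps{(e^{hY}-1)u}{w}|\leq Ch^\alpha\nd u_D\nd w_H ,
$$
where $C$ depends only on $\alpha$ and on the step.
\end{prop}

The identity $Yu=\lambda(e^{Y/\lambda}-1)u-\lambda\int_0^{1/\lambda}(e^{hY}-1)Yu\,dh$ then gives the form that we use.

\begin{cor}\label{cor_comm}
For $\lambda>0$, $\;|\ps{Yu}{w}|\leq C\lambda^{1-\alpha}\big(\nd u_D+\lambda^{-1}\nd{Yu}_D\big)\nd w_H$.
\end{cor}

\subsection{Random polynomial phases}

We denote the Hilbert--Schmidt norm by $\nd{\cdot}_{HS}$.

\begin{lem}\label{lem_random}
Let $d\geq4$ and $L\geq1$. There exist integers $M\geq2$ and $k_0$ with the following property. Let $T\geq1$, let $\Db$ be a skew-adjoint operator on a Hilbert space, and let $B_z$, $z\in[-1,1]^{d-2}$, be a measurable family of operators with values in this space. Assume that
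$$
\nd{B_z}\leq1,\qquad\nd{B_z}_{HS}\leq T^L,\qquad\nd{(1-\Db)^{-n}B_z}\leq C_nT^{-n}\quad(n\geq1).
$$
Consider the ball $|P|\leq T^{-3/4}$ in the space of real polynomials of degree at most $k_0$ in two variables. Then
$$
\Big\|\int e^{P(z_1,z_2)\Db}B_z\,dz\Big\|\leq T^{-\frac1{2M}}
$$
for all $P$ in this ball outside a subset of relative measure at most $CT^{-L}$. The constant $C$ depends only on $d$, $L$ and the $C_n$.
\end{lem}

\subsection{Definable sets}

``Definable'' refers to the o-minimal structure $\Rb_{\rm an,exp}$. We use the following standard facts \cite{dries_miller}.
\begin{itemize}
\item A bounded definable function of one variable has a limit at $+\infty$.
\item A definable set is a finite union of $C^1$ submanifolds. If one of them has dimension at least $e$, some coordinate projection of the set on $\Rb^e$ has an interior point.
\item In a definable family of subsets of $\Rb$, the number of connected components is bounded.
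\end{itemize}
We also use the following theorem, see \cite{clr} and \cite[Theorem 1.3]{cluckers_miller}. If $\Phi(y,w)$ is globally subanalytic, and integrable in $w$ for each $y$, then $\int\Phi(y,w)dw$ is a polynomial in globally subanalytic functions of $y$ and their logarithms. In particular it is definable.

\begin{lem}\label{lem_tame}
Let $1\leq\ell\leq J$, and let $(\Zc_T)_{T\geq T_0}$ be a definable family of subsets of a closed box $\Kc\subset\Rb^J$. Assume that the $T^{-2}$-neighbourhood of $\Zc_T$ has measure $O(T^{-2\ell})$. Then there is a compact set $\Ec_\Kc\subset\Kc$, which is a finite union of $C^1$ submanifolds of codimension at least $\ell$, such that every compact subset of $\Kc\setminus\Ec_\Kc$ is disjoint from $\Zc_T$ for large $T$.
\end{lem}

\section{The $L^2$-estimate}\label{sec_L2}

This section contains the proofs of Theorem~\ref{thm_L2} and Lemma~\ref{lem_smooth}. We first replace small caps of the surface by polynomial models.

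Let $\Pc_k$ be the space of real polynomials of degree at most $k$ on $\Rb^{d-1}$, where $k\geq2$. For $\beta\in\Pc_k$, let $n_\beta$ be the Taylor polynomial of order $k$ of $e^\beta$ at $0$. Let $\Pc_k^*$ be the open set where $\det\nabla^2n_\beta(0)\neq0$. For small $\sigma$ we put
$$
F_\beta(s,t)=\chi(t)\,e^{tX_{(s,1)}/n_\beta(s)},\qquad
\Ab_{\beta,\sigma}=\int_{|s|\leq\sigma}F_\beta(s,\cdot)\,ds .
$$

\begin{prop}\label{prop_measure}
For every $L\geq1$ there exist $c_0\in(0,1/4)$ and $k_0$ such that, for $k\geq k_0$ and $\Kc\subset\Pc_k^*$ compact,
$$
\big|\{\beta\in\Kc:\nd{\phi_T\Ab_{\beta,\sigma}}>T^{-\frac12-c_0}\}\big|\lesssim T^{-L}
$$
for all large $T$ and all $\sigma\leq T^{-1/k}$.
\end{prop}

\begin{prop}\label{prop_exc}
For every $\ell\geq1$ there exist $c_0\in(0,1/4)$ and $k_0$ with the following property. For $k\geq k_0$ there is a closed subset $\Ec$ of $\Pc_k^*$, which is a countable union of $C^1$ submanifolds of codimension at least $\ell$, such that
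$$
\nd{\omega_T*\Ab_{\beta,\sigma}}\lesssim T^{-\frac12-\frac{c_0}2},\qquad\sigma=T^{-2/k},
$$
for large $T$, uniformly for $\beta$ in any compact subset of $\Pc_k^*\setminus\Ec$.
\end{prop}

It is essential that $c_0$ does not depend on $k$.

We will also use the dilations $U(b)h(t)=h(e^bt)$. Since $\chi$ is Lipschitz, multiplying $n_\beta(s)$ by $e^b$, $|b|\leq1$, changes $F_\beta(s,\cdot)$ into $U(-b)F_\beta(s,\cdot)+O(|b|)$. Now $U(b)-1=\int_0^bt\partial_tU(b')db'$, and $\omega_T*\partial_t=O(T)$. Therefore:
\begin{equation}\label{eq_stable}
\begin{array}{c}
\text{multiplying $n_\beta$ by $e^{b(s)}$, where $|b(s)|\leq\varepsilon\leq1$ for $|s|\leq\sigma$,}\\
\text{changes $\omega_T*\Ab_{\beta,\sigma}$ by $O(T\varepsilon)$.}
\end{array}
\end{equation}

\subsection{Proof of Theorem~\ref{thm_L2}}

We apply Proposition~\ref{prop_exc} with $\ell=\dim SO(d)+1$, and choose $k\geq k_0$ with $k\geq8(d-1)/c_0$. For $\rho\in\Cc$ and $O\in SO(d)$, let $\beta_O(\rho)\in\Pc_k^*$ be the Taylor polynomial of $\log|O(s,1)|_\rho$ at $s=0$. We define
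$$\Uc=\{\rho\in\Cc:\beta_O(\rho)\notin\Ec\text{ for all }O\in SO(d)\}.$$
This set is open in the $C^k$ topology, because $\Ec$ is closed and $SO(d)$ is compact.

Let $P$ range over the polynomials of degree at most $k$ on $\Rb^d$. The first $d-1$ components of $O^{-1}\theta$ are local coordinates on the sphere near $O(0,1)$. So the affine map $P\mapsto\beta_O(\rho+P)$ is onto, and $(O,P)\mapsto\beta_O(\rho+P)$ is a submersion. The preimage of $\Ec$ is then a countable union of submanifolds of codimension greater than $\dim SO(d)$. Its projection on the space of $P$ has measure zero. This proves the density statement.

Finally let $\rho\in\Uc$, and use (\ref{eq_caps}) with $\sigma=T^{-2/k}$. We have $|O(s,1)|_\rho=n_{\beta_O(\rho)}(s)+O(\sigma^{k+1})$ for $|s|\leq\sigma$. We conjugate each inner integral by the automorphism $O$, and apply (\ref{eq_stable}) and Proposition~\ref{prop_exc}. For large $T$,
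$$
\nd{\omega_T*\Ab}\lesssim\sigma^{1-d}\big(T^{-\frac12-\frac{c_0}2}+T\sigma^{k+1}\big)\lesssim T^{-\frac12-\frac{c_0}4}.
$$
For bounded $T$ the estimate is trivial. Thus Theorem~\ref{thm_L2} holds with $c=c_0/4$.

\subsection{The exceptional set}

Here we deduce Proposition~\ref{prop_exc} from Proposition~\ref{prop_measure}, applied with $L=8\ell$. We may assume $\dim\Pc_k\geq\ell$. Fix a closed box $\Kc\subset\Pc_k^*$ and a compact neighbourhood $\Kc'$ of $\Kc$ in $\Pc_k^*$. Let $W=\omega_T*\Ab_{\beta,\sigma}$ with $\sigma=T^{-2/k}$.

We have $|\hat\omega(\tau)|\lesssim\min(|\tau|,|\tau|^{-1})$. So the frequencies outside the range $T^{1/4}\lesssim|\tau|\lesssim T^2$ contribute $O(T^{-3/4})$ to $W$. Proposition~\ref{prop_measure} applies to each dyadic $T'\in[T^{1/4},T^2]$. Hence, for $\beta\in\Kc'$ outside a set of measure $O(T^{-2\ell})$,
\begin{equation}\label{eq_W}
\nd W\lesssim T^{-\frac34}+\sum_{T'}\min\Big(\frac{T'}T,\frac T{T'}\Big)T'^{-\frac12-c_0}\lesssim T^{-\frac12-c_0}.
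\end{equation}

We now replace $\nd W$ by a definable quantity. Let $\delta=T^{-14}$, let $S$ be the mean of $R(x)$ over $x\in\delta.\Bc$, and put $V=WS1_\Bc$. Lemma~\ref{lem_smooth} gives $\nd{WE_j}\lesssim T2^{-j/6}$ for $j\geq0$, and (\ref{eq_Ej}) gives $\nd{E_j(1-S)}\lesssim\min(1,2^j\delta)$. Summing over $j$, we find $\nd{W(1-S)}\lesssim T\delta^{1/7}=T^{-1}$. With (\ref{eq_local}),
$$\nd V\leq\nd W\lesssim\nd V+T^{-1}.$$
The kernel of $V$ at $((t,x),y)$ is
$$
\frac{1_\Bc(y)}{|\delta.\Bc|}\int_{|s|\leq\sigma}\int\omega_T(t-t')\chi(t')\,
1_{\delta.\Bc}\Big(\exp\big(-t'X_{(s,1)}/n_\beta(s)\big)x^{-1}y\Big)\,dt'ds .
$$
It has bounded support, and $\nd V_{HS}\lesssim T^{14Q}$. The integrand is globally subanalytic in all the variables, including $\beta\in\Kc$ and $T\geq T_0$. For an integer $M'$, the function
$$I(T,\beta)=\tr\,(V^*V)^{M'}$$
is the integral of a finite product of such integrands, so it is definable. It satisfies $\nd V^{2M'}\leq I\leq\nd V^{2M'-2}\nd V_{HS}^2$.

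Let $\Zc_T=\{\beta\in\Kc:I(T,\beta)>T^{-M'(1+c_0)}\}$. On $\Kc\setminus\Zc_T$ we have $\nd W\lesssim T^{-1/2-c_0/2}$. If $M'$ is fixed large enough, then on $\Zc_T$ we have $\nd W\geq T^{-1/2-3c_0/4}$ for large $T$. By (\ref{eq_stable}), half of this lower bound holds on the $T^{-2}$-neighbourhood of $\Zc_T$. By (\ref{eq_W}), this neighbourhood has measure $O(T^{-2\ell})$.

Lemma~\ref{lem_tame} now provides a set $\Ec_\Kc$. We take for $\Ec$ the union of these sets over a locally finite covering of $\Pc_k^*$ by closed boxes. This proves Proposition~\ref{prop_exc}.

\subsection{A frequency decomposition}\label{subsec_dec}

Let $\beta$ range over a compact subset of $\Pc_k^*$, and write $n=n_\beta$. Choose $s_0>0$ so that, on $|s|\leq2s_0$, $n$ is bounded below and $\nabla n$ is injective with Jacobian bounded away from zero, uniformly in $\beta$. For $\tau\in\Rb$ we put
$$
H=X_{(s,1)}-i\tau n(s),\qquad Y_j=\partial_{s_j}H\quad(j<d),\qquad \nu(s)=(\nabla n,\;n-s\cdot\nabla n).
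$$
The representation $x\mapsto e^{-i\tau\nu(s)\cdot\underline x}R(x)$ has generators $X_j-i\tau\nu_j$. These are $Y_1,\dots,Y_{d-1}$ and $H-\sum_{j<d}s_jY_j$. For $\varphi\in C_c^\infty(N)$ and $\Lambda\geq1$, let
$$
S_\Lambda[\varphi]=\int\varphi_\Lambda(x)e^{-i\tau\nu(s)\cdot\underline x}R(x)\,dx,\qquad
\varsigma=\min(1,\Lambda/|\tau|).
$$
These operators are uniformly bounded. If $\partial$ is a derivative in $s$, $\tau$ or $\beta$, then
\begin{equation}\label{eq_rules}
\begin{aligned}
(X_j-i\tau\nu_j)S_\Lambda[\varphi]&=-\Lambda\,S_\Lambda[\tilde X_j\varphi],\\
\partial S_\Lambda[\varphi]&=-i\Lambda^{-1}\sum_j\partial(\tau\nu_j)\,S_\Lambda[\underline x_j\varphi].
\end{aligned}
\end{equation}
Moreover, for $g\in\Hc$,
\begin{equation}\label{eq_orth}
\int_{|s|\leq2s_0}\nd{S_\Lambda[\varphi]g}^2ds\lesssim\varsigma^{d-1}\nd g^2 .
\end{equation}
This is trivial when $\varsigma=1$. Otherwise write $x=(x',x'')$ with $x'=(\underline x_1,\dots,\underline x_{d-1})$. We use Minkowski's inequality in $x''$, the change of variable $s\mapsto\tau\nabla n(s)$, and Plancherel's formula in $x'$. The square root of the left side is then at most
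$$C|\tau|^{-\frac{d-1}2}\int\nd{\varphi_\Lambda(\cdot,x'')}_2\,dx''\,\nd g\lesssim(\Lambda/|\tau|)^{\frac{d-1}2}\nd g .$$

Let $\psi\in C_c^\infty(N)$ have integral $1$. Then $\psi_2-\psi=-\sum_{j\leq d}\tilde X_j\psi^j$ for some $\psi^j\in C_c^\infty(N)$. Indeed, $\psi_2-\psi$ is the Euclidean divergence of a compactly supported smooth field. Each coordinate derivative is a sum of operators $h\mapsto\tilde A(qh)$ with $q$ a polynomial, and each $\tilde A$ is a combination of products of the $\tilde X_j$. By (\ref{eq_rules}), if $\Lambda$ runs over the numbers $2^i\Lambda_0$, $i\geq0$, we have in the strong topology
\begin{equation}\label{eq_partition}
1=S_{\Lambda_0}[\psi]+\sum_\Lambda\sum_{j\leq d}K_{j,\Lambda},
\end{equation}
where
$$
K_{j,\Lambda}=\Lambda^{-1}Y_jS_\Lambda[\psi^j-s_j\psi^d]\quad(j<d),\qquad
K_{d,\Lambda}=\Lambda^{-1}HS_\Lambda[\psi^d].
$$

\begin{lem}\label{lem_line}
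Let $\alpha<1/2$ and $j<d$. Let $w(s)\in\Hc$ vanish for $|s|>s_0$. Then, for each value of the coordinates other than $s_j$,
\begin{equation}\label{eq_line}
\Big\|\int K_{j,\Lambda}^*w\,ds_j\Big\|\lesssim(\varsigma\Lambda)^{-\alpha}\Big(\int\nd w_H^2\,ds_j\Big)^{\frac12}.
\end{equation}
With $\nd w_*^2=\int\nd w_H^2\,ds$, we also have
\begin{equation}\label{eq_full}
\Big\|\int K_{j,\Lambda}^*w\,ds\Big\|\lesssim(\varsigma\Lambda)^{-\alpha}\varsigma^{\frac{d-1}2}\nd w_*,\qquad
\Big\|\int K_{d,\Lambda}^*w\,ds\Big\|\lesssim\Lambda^{-1}\varsigma^{\frac{d-1}2}\nd w_* .
\end{equation}
\end{lem}

\begin{proof}
Fix the coordinates other than $s_j$. On $L^2(\Rb,ds_j;\Hc)$, consider $H$ and $D=\varsigma\partial_{s_j}$. They belong to a unitary representation of a nilpotent group, whose Lie algebra consists of $\Rb D$ and of polynomial maps of $s_j$. The step is at most $\max(2m,k+1)$: a bracket containing $H$ exactly $a\geq2$ times lies in the layer $a$ and has degree at most $a$ in $s_j$. We have $[D,H]=\varsigma Y_j$.

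Let $\vartheta(s)$ be smooth, equal to $1$ for $|s|\leq s_0$ and supported in $|s|\leq2s_0$. Let $g\in\Hc$ and $u=\vartheta S_\Lambda[\psi^j-s_j\psi^d]g$. Corollary~\ref{cor_comm} with $\lambda=\varsigma\Lambda$ gives
$$
\Big|\int\ps{K_{j,\Lambda}g}{w}\,ds_j\Big|\lesssim(\varsigma\Lambda)^{-\alpha}\big(\nd u_D+\nd{\Lambda^{-1}Y_ju}_D\big)\Big(\int\nd w_H^2\,ds_j\Big)^{\frac12}.
$$
Since $\varsigma|\tau|\leq\Lambda$, (\ref{eq_rules}) shows that
$$\nd u_D^2+\nd{\Lambda^{-1}Y_ju}_D^2\lesssim\sum_\varphi\int_{|s|\leq2s_0}\nd{S_\Lambda[\varphi]g}^2ds_j ,$$
where $\varphi$ runs over a fixed finite set of test functions. Bounding this sum by $C\nd g^2$ gives (\ref{eq_line}). Integrating it in the other coordinates, with Cauchy--Schwarz and (\ref{eq_orth}), gives the first bound of (\ref{eq_full}). For the second, we move $H$ onto $w$ and use (\ref{eq_orth}).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_smooth}]
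When $\tau=0$ we have $\varsigma=1$ and $n$ plays no role, so we may take $s_0=1$. For $h\in\Hc$, the vector $w(s)=\big(\int b(s,r)e^{rH}dr\big)^*h$ satisfies $\nd w_H\lesssim\nd h$, by integration by parts. Let $g=E_jg$. We use (\ref{eq_partition}), (\ref{eq_full}) with $\alpha=1/3$, and (\ref{eq_Ej}):
$$
\Big|\int_{|s|\leq1}\ps gw\,ds\Big|\lesssim\big(\Lambda_0^24^{-j}+\Lambda_0^{-1/3}\big)\nd g\nd h .
$$
It remains to take $\Lambda_0=2^{j/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_measure}}

We may assume $L\geq2Q+2$. Let $M$ and $k_0$ be given by Lemma~\ref{lem_random}, and put
$$c=\frac1{4M},\qquad\alpha=\frac12-\frac c6,\qquad c_0=\frac c7 .$$
We apply Subsection~\ref{subsec_dec} on a compact neighbourhood $\Kc'$ of $\Kc$ in $\Pc_k^*$, with $T$ so large that $\sigma\leq s_0$.

\subsubsection{Reduction to the frequencies $\Lambda$ close to $T$}

Let $\hat F_\beta(s,\tau)$ be the Fourier transform of $F_\beta$ in $t$. Since
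$$(n\partial_t-X_{(s,1)})F_\beta=n\chi'(t)e^{tX_{(s,1)}/n},$$
Plancherel's formula gives
\begin{equation}\label{eq_transport}
\int\nd{\hat F_\beta(s,\tau)f}_H^2\,d\tau\lesssim\nd f^2 .
\end{equation}
For $T/2\leq|\tau|\leq2T$, we insert (\ref{eq_partition}) with $\Lambda_0=T^{1/2}$, and take $w=1_{|s|\leq\sigma}\hat F_\beta f$. We use $d\geq4$ in the form $\varsigma^{(d-1)/2}\leq\varsigma^{3/2}$. By (\ref{eq_orth}) and (\ref{eq_full}), the contributions to $\int w\,ds$, divided by $\nd w_*$, are as follows.
\begin{itemize}
\item The term $S_{\Lambda_0}[\psi]$ gives $O(T^{-3/4})$, and the terms $K_{d,\Lambda}$ give $O(T^{-1})$ in total.
\item For $j<d$ and $\Lambda<T^{1-c}$, each term gives $O(T^{-\alpha}\varsigma^{1/2})$. The total is $O(T^{-\alpha-c/2})$.
\item For $j<d$ and $\Lambda>T^{1+c}$, each term gives $O(\Lambda^{-\alpha})$. The total is $O(T^{-\alpha-c/3})$.
\end{itemize}
Let $K_j(s,\tau)$ be the sum of the $K_{j,\Lambda}$ over $T^{1-c}\leq\Lambda\leq T^{1+c}$. Fix $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ near $\supp\chi$, and let $\Pi=\tilde\chi\phi_T$. Since $(1-\tilde\chi)\phi_T\Ab_{\beta,\sigma}=O(T^{-1})$, we have shown that
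\begin{equation}\label{eq_reduction}
\phi_T\Ab_{\beta,\sigma}=\sum_{j<d}B_j(\beta)+O(T^{-\frac12-\frac c6}),\quad
B_j(\beta)=\Pi\int_{|s|\leq\sigma}K_j(s,D_t)^*F_\beta(s,\cdot)\,ds .
\end{equation}

\subsubsection{Perturbation of the surface}

Fix $j<d$ and $\beta\in\Kc'$, and let $z\in\Rb^{d-2}$ denote the coordinates of $s$ other than $s_j$. Let $P=P(z_1,z_2)$ have degree at most $k_0$, with $|P|\leq T^{-3/4}$. The function $n_{\beta+P}-n_\beta e^P$ vanishes to order $k+1$ at $s=0$, and vanishes identically for $P=0$. So for $|s|\leq\sigma$,
$$
n_{\beta+P}=n_\beta e^{b(s)},\qquad b-P=O(T^{-\frac34}\sigma^{k+1})=O(T^{-\frac74}).
$$
In particular $F_{\beta+P}=U(-b)F_\beta+O(T^{-3/4})$.

By (\ref{eq_rules}), the multiplier $\phi(\tau/T)K_j(s,\tau)^*$ is $O(T^c)$, and so are its derivatives by $\tau\partial_\tau$ and $\nabla_\beta$. Conjugation by $U(b)$ dilates $t$ and $\tau$ by $e^{\pm b}$. Hence we may replace $\beta+P$ by $\beta$ in $K_j$, and move $U(-b)$ to the left of $\Pi K_j^*$, with an error $O(T^{c-3/4})$. Finally,
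$$\nd{(U(-b)-U(-P))\Pi}\lesssim T|b-P|\lesssim T^{-3/4}.$$
We obtain
\begin{equation}\label{eq_perturb}
B_j(\beta+P)=\int_{[-1,1]^{d-2}}U(-P(z_1,z_2))\,\Pi\,C_z\,dz+O(T^{c-\frac34}),
\end{equation}
where the operators
$$
C_z=1_{[T/2,2T]}(|D_t|)\int1_{|s|\leq\sigma}K_j(s,D_t)^*F_\beta(s,\cdot)\,ds_j
$$
do not depend on $P$.

\subsubsection{Conclusion}

We check the hypotheses of Lemma~\ref{lem_random}, on the space $L^2((0,\infty),dt/t;\Hc)$ and with $\Db=-t\partial_t$. On this space $U(-b)=e^{b\Db}$ is unitary. The measures $dt$ and $dt/t$ are comparable on the compact set where our functions live.

For $\Lambda\geq T^{1-c}$ we have $\varsigma\Lambda\gtrsim T^{1-2c}$. So (\ref{eq_line}) and (\ref{eq_transport}) give $\nd{C_z}\lesssim T^{c-\alpha}$. We put $B_z=c'T^{\alpha-c}\,\Pi C_z1_\Bc$, with a small constant $c'$, so that $\nd{B_z}\leq1$.

For each $s$ and $\tau$, $K_j^*\hat F_\beta$ is a convolution with a function of size $O(T^{2Q})$ supported in a fixed compact set. Hence $\nd{B_z}_{HS}\leq T^{2Q+2}\leq T^L$ for large $T$.

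Lastly, $\phi_T=T^{-n}\partial_t^n\phi^{[n]}(D_t/T)$ with $\phi^{[n]}(\tau)=\phi(\tau)/(i\tau)^n$. Also $\tilde\chi\partial_t^n=\sum_{i\leq n}\Db^i\tilde\chi_i$ with $\tilde\chi_i\in C_c^\infty(0,\infty)$. Therefore $\nd{(1-\Db)^{-n}\Pi}\leq C_nT^{-n}$.

By Lemma~\ref{lem_random}, (\ref{eq_local}) and (\ref{eq_perturb}),
$$
\nd{B_j(\beta+P)}\lesssim T^{c-\alpha-\frac1{2M}}+T^{c-\frac34}\lesssim T^{-\alpha-c},
$$
except for a proportion $O(T^{-L})$ of the polynomials $P$. We integrate over $\beta\in\Kc'$ and use Fubini's theorem. This shows that $\nd{B_j(\beta)}\lesssim T^{-\alpha-c}$ for $\beta\in\Kc$ outside a set of measure $O(T^{-L})$. With (\ref{eq_reduction}), Proposition~\ref{prop_measure} follows.

\subsection{Proofs of the tools}\label{subsec_technical}

\subsubsection{Proof of Proposition~\ref{prop_comm}}

Let $\Delta_h=e^{hY}-1$. The claim is a bound for the norm of $(1+H)^{-1}\Delta_h(1-D)^{-1}$, which is the image of a finite measure. By Subsection~\ref{subsec_transf}, we may therefore work in the regular representation of the free nilpotent group generated by $D$ and $H$. Let $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_r$ be its Lie algebra, $r\geq2$.

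Let $\Theta(h)\leq2$ be the best constant in $|\ps{\Delta_hu}{w}|\leq\Theta(h)\nd u_D\nd w_H$, for test functions $u,w$. Using the automorphism which multiplies $D$ by $\varepsilon$ and fixes $H$, we get
\begin{equation}\label{eq_scaling}
|\ps{\Delta_hu}{w}|\leq\Theta(h/\varepsilon)\nd u_{\varepsilon D}\nd w_H .
\end{equation}
The same bound holds with $\nd u_D\nd w_{\varepsilon H}$.

\paragraph{Calculus.}
Let $\Psi^i$ be the class of left-invariant, properly supported, classical pseudodifferential operators of order $i$ on this group (see \cite[\S18.1]{hormander}). By ``symbol'' we mean the principal symbol, a homogeneous function on $\mathfrak g^*\setminus0$. The symbol of $A\in\mathfrak g$ is $i\xi(A)$.

An operator $P\in\Psi^0$ with symbol $p$ is bounded on $L^2$. The commutator $[A,P]$ is in $\Psi^0$ and has symbol $\partial_Ap$, where $\partial_A$ is the linear vector field with $\partial_A\xi(B)=\xi([A,B])$. If $p\geq0$ and $\kappa>0$, taking a square root of $p+\kappa$ gives G\aa rding's inequality
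$$\Re\ps{Pu}{u}\geq-\kappa\nd u^2-\nd{Zu}\nd u,\qquad\text{with } Z\in\Psi^{-1}.$$

Let $\eta\geq0$ be a test function on $\mathfrak g$ with integral $1$, and let $J_\mu=1-\int\eta(B)e^{B/\mu}dB$ for $\mu\geq1$. This operator has symbol $1$. The norms of $J_\mu$ and $[A,J_\mu]$ are bounded uniformly in $\mu$; for the second, the vector field $B\mapsto[A,B]$ commutes with scalar dilations. Also $\nd{ZJ_\mu}\to0$ as $\mu\to\infty$, for each $Z\in\Psi^{-1}$. By G\aa rding's inequality, every non-zero symbol $p$ of order $0$ is thus the symbol of an operator of norm at most $3\sup|p|$.

\paragraph{Thin neighbourhoods of a transversal hyperplane.}
Let $A\in\{D,H\}$ and $B\in\mathfrak g$. Let $p$ be a real symbol of order $0$, such that $\xi([A,B])>0$ on $\supp p$. Put $b(\xi)=\xi(B)/|\xi|$ and $p_\varepsilon=p\,\varphi(b/\varepsilon)$, where $\varphi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. We claim that for small $\varepsilon$ there is $P\in\Psi^0$ with symbol $p_\varepsilon$ such that
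\begin{equation}\label{eq_thin}
\nd{Pu}_{\varepsilon A}\leq C\varepsilon^{1/2}\nd u_A ,
\end{equation}
with $C$ independent of $\varepsilon$.

Take a symbol $\tilde p$ equal to $1$ on $\supp p$, with $\xi([A,B])>0$ on its support. Take a bounded smooth function $\Gamma$ with $\Gamma'\geq0$, $\Gamma'=1$ on $[-2,2]$ and $\Gamma'=0$ outside $[-3,3]$. Let $q=\tilde p^2\Gamma(b/\varepsilon)$. We have $\partial_Ab=\xi([A,B])/|\xi|+O(|b|)$. So for small $\varepsilon$, $\partial_Aq$ is bounded below uniformly, and is at least $c/\varepsilon$ on $\supp p_\varepsilon$. Hence
$$
p_\varepsilon^2+\varepsilon^2(\partial_Ap_\varepsilon)^2\leq C\varepsilon(\partial_Aq+C).
$$
Choose operators $P'$ and $\Xi$ with symbols $p_\varepsilon$ and $q$, and with norms bounded uniformly in $\varepsilon$. We have $|\ps{[A,\Xi]u}{u}|\leq2\nd\Xi\nd u\nd{Au}$. G\aa rding's inequality with $\kappa=\varepsilon$ gives
$$
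\nd{P'u}^2+\varepsilon^2\nd{[A,P']u}^2\leq C\varepsilon\nd u_A^2+\nd{Zu}\nd u
$$
for some $Z\in\Psi^{-1}$. Since $AP'=[A,P']+P'A$, the same bound holds for $\nd{P'u}_{\varepsilon A}^2$, up to a constant. We take $P=P'J_\mu$, with $\mu$ so large that $\nd{ZJ_\mu}\leq\varepsilon$. As $\nd{J_\mu u}_A\leq C\nd u_A$, this proves (\ref{eq_thin}).

\paragraph{A partition of unity.}
Let $\Omega_j$ be the set of unit covectors vanishing on $\mathfrak g_1\oplus\dots\oplus\mathfrak g_j$; thus $\Omega_r$ is empty. By downward induction on $j$, we construct finitely many operators $P_i\in\Psi^0$ with real symbols, elements $A_i\in\{D,H\}$, and numbers $\varepsilon_i\leq1$, $\kappa_i>0$, such that
\begin{equation}\label{eq_Pi}
\nd{P_iu}_{\varepsilon_iA_i}\leq\kappa_i\varepsilon_i^\alpha\nd u_{A_i},\qquad\sum_i\kappa_i<\frac12,
\end{equation}
and such that the sum of their symbols is $1$ near $\Omega_j$.

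Suppose this is done for $j+1$, and let $1-e$ be the sum of the symbols. A point $\xi$ of the compact set $\Omega_j\cap\supp e$ does not vanish on $\mathfrak g_{j+1}=[D,\mathfrak g_j]+[H,\mathfrak g_j]$. So $\xi([A,B])>0$ for some $A\in\{D,H\}$ and $B\in\mathfrak g_j$. Take finitely many symbols $\chi_l$, with sum $1$ near that compact set, such that one pair $(A_l,B_l)$ works on the whole support of $\chi_l$. We add the operators given by (\ref{eq_thin}) for $p=e\chi_l$. Their constants are $C\varepsilon^{1/2-\alpha}$, which are as small as we wish. Since $\xi(B_l)=0$ on $\Omega_j$, the new sum of symbols is $1$ near $\Omega_j$.

At the end, the remaining symbol vanishes near $\Omega_1=\{\xi(D)=\xi(H)=0\}$. So there are $Z_0,Z_1,Z_2\in\Psi^{-1}$ with
$$
1=\sum_{A_i=D}P_i+\sum_{A_i=H}P_i^*+Z_0+Z_1D+HZ_2 .
$$

\paragraph{The recursion.}
For $Z\in\Psi^{-1}$, the operators $\Delta_hZ$ and $Z\Delta_h$ are $O(h)$, because $YZ$ and $ZY$ are bounded. For $P\in\Psi^0$, $[\Delta_h,P]$ is $O(h)$, because $[Y,P]$ is bounded. We insert the last identity between $\Delta_h$ and $u$, and commute $P_i^*$ and $HZ_2$ with $\Delta_h$. This gives
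$$
|\ps{\Delta_hu}{w}|\leq\sum_{A_i=D}|\ps{\Delta_hP_iu}{w}|+\sum_{A_i=H}|\ps{\Delta_hu}{P_iw}|+Ch\nd u_D\nd w_H .
$$
By (\ref{eq_scaling}) and (\ref{eq_Pi}),
$$\Theta(h)\leq\sum_i\kappa_i\varepsilon_i^\alpha\,\Theta(h/\varepsilon_i)+Ch .$$
For $0<h_0<1$, the finite number $\Theta_0=\sup_{h\geq h_0}h^{-\alpha}\Theta(h)$ therefore satisfies $\Theta_0\leq\max(2,\frac12\Theta_0+C)$. It is bounded independently of $h_0$, and the proposition is proved.

\subsubsection{Proof of Lemma~\ref{lem_random}}

Let $q\geq64(3L+1)$ be an even integer, and put $M=q^2/4$ and $k_0=2q$. Let $P=T^{-3/4}P_0$, where $P_0$ is a standard Gaussian vector in the space of polynomials. Denote by $W$ the operator to be estimated. The Gaussian density is bounded below on the unit ball. By Chebyshev's inequality, it suffices to show that $\mathbb E\tr(W^*W)^M\lesssim T^{-L-1}$. This expectation is the integral over $(z^1,\dots,z^{2M})$ of
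$$
\mathbb E\tr\Big(B_{z^1}^*e^{(P(z^2)-P(z^1))\Db}B_{z^2}\cdots B_{z^{2M-1}}^*e^{(P(z^{2M})-P(z^{2M-1}))\Db}B_{z^{2M}}\Big).
$$
The modulus of this integrand is at most $T^{2L}$.

The polynomials of degree at most $q$ in two variables form a space of dimension greater than $2M$. For each $i$, choose measurably such a polynomial $P_i^-$ of norm $1$, depending only on the points $z^l$ with $l<i$ and vanishing at them. Choose $P_i^+$ in the same way for the points $z^l$ with $l>i$. Call the tuple good if, for some $i$, both $|P_i^-(z^i)|$ and $|P_i^+(z^i)|$ are at least $T^{-1/16}$.

For a good tuple, $P_i^-P_i^+$ is a multiple of a unit vector $P'$ which vanishes at all the points except $z^i$, and $|P'(z^i)|\gtrsim T^{-1/8}$. We average first over the component of $P_0$ along $P'$. This replaces $B_{z^i}$ by $e^{\delta^2\Db^2/2}B_{z^i}$, where $T^{-7/8}\lesssim\delta\lesssim1$. The norm of this operator is $O((\delta T)^{-n})$ for every $n$. Using two other factors for the Hilbert--Schmidt norms, we see that good tuples contribute $O(T^{-n})$ for every $n$.

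For a tuple that is not good, there is a sign $\pm$ such that $|P_i^\pm(z^i)|<T^{-1/16}$ for at least $M$ indices $i$. A polynomial of norm $1$ and degree at most $q$ is smaller than $\varepsilon$ in modulus on a subset of the square of measure $O(\varepsilon^{1/q})$ \cite{carbery_wright}. We integrate successively in the points, starting with the last one for the sign $-$ and with the first one for the sign $+$. These tuples thus have measure $O(T^{-M/16q})=O(T^{-q/64})$, and they contribute $O(T^{-L-1})$. The lemma is proved.

\subsubsection{Proof of Lemma~\ref{lem_tame}}

The functions $\beta\mapsto\min(1,\dist(\beta,\Zc_T))$ are $1$-Lipschitz. Being definable in $T$, they have a limit as $T\to\infty$, and the convergence is uniform on $\Kc$. Let $\Ec_\Kc$ be the zero set of the limit. It is compact and definable, and it has the last property in the lemma.

Suppose that its dimension is at least $e=J-\ell+1$. Then some coordinate projection $\pi$ on $\Rb^e$ has $|\pi(\Ec_\Kc)|>0$. The hypothesis gives
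$$|\pi(\Zc_T)|\lesssim T^{2(J-e)}T^{-2\ell}=T^{-2}.$$
We thicken $\pi(\Zc_T)$ by $\varepsilon\leq1$ in each of the $e$ coordinate directions in turn. At each stage the sections by parallel lines have a bounded number of components, so the measure increases by at most $C\varepsilon$, uniformly in $T$. Each point of $\pi(\Ec_\Kc)$ lies in the thickened set for all large $T$. By Fatou's lemma, $|\pi(\Ec_\Kc)|\leq C\varepsilon$ for every $\varepsilon$, which is a contradiction.

\section{Counterexamples}\label{sec_counter}

Here we prove Theorem~\ref{thm_counter}. On $\Rb^{d+2}$, with coordinates $(x',r,z,u)$ and $x'\in\Rb^{d-1}$, we consider
$$
X_j=\partial_{x_j}\quad(j<d),\qquad X_d=\partial_r+a(x',r)\,\partial_z+b(x',r,z)\,\partial_u ,
$$
where $a$ and $b$ are polynomials. Give weight $1$ to $x'$ and $r$, weight $1+\deg a$ to $z$, and let $m_0-1$ be the weighted degree of $b$. These fields are complete and divergence free. They generate a nilpotent Lie algebra of step at most $\max(m_0,1+\deg a)$. So they define a measure-preserving action of $N_{d,m}$ for every $m$ at least this large. By Subsection~\ref{subsec_transf}, it suffices to show that no maximal inequality holds uniformly for these actions. Our test functions are non-negative and lower semicontinuous, so rational radii give the same supremum.

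Let $v=v_d(s,1)$. The element $\exp X_v$ moves $(x',r_0,z,u)$ along the line $r\mapsto(o+rs,r)$, where $o=x'-r_0s$, up to $r_1=r_0+v_d$. The last two coordinates become $z_1=z(r_1)$ and $u_1$, where
$$
z(r)=z+\int_{r_0}^ra(o+r's,r')\,dr',\qquad u_1=u+\int_{r_0}^{r_1}b(o+rs,r,z(r))\,dr .
$$
For integers $K$ and $i$, let $\zeta_{K,i}$ be the polynomial $r^K(1-r)^Kq(r)$, with $\deg q\leq i$, whose moments on $[0,1]$ of orders $0,\dots,i$ are $0,\dots,0,1$. It exists because the weight $r^K(1-r)^K$ is positive. For a homogeneous polynomial $h$ of degree $i$,
\begin{equation}\label{eq_moments}
\int_0^1h(o+rs)\,\zeta_{K,i}(r)\,dr=h(s).
\end{equation}

\subsection{Exponents below $2$}

We prove b). Choose a basis of $\Rb^d$ in which $y(s)=1/|(s,1)|_\rho$ satisfies $y(0)=1$ and $\nabla y(0)\neq0$. Let $K\geq4$, and let $\sum_{i\leq K}h_i$ be the Taylor polynomial of $y+\frac12(y-1)^2$ at $0$, with $h_i$ homogeneous of degree $i$. We take $a=0$ and $b=\sum_ih_i(x')\zeta_{K,i}(r)$, and omit the variable $z$.

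Let $\eta$ be small, and let $|x'|\leq1$ and $|r_0|,|s|,|t-1|\leq\eta$. On the surface $|v|_\rho=t$ we have $v_d=ty(s)$. So $r_1=1+O(\eta)$, and (\ref{eq_moments}) gives
$$
u_1-r_1=u-r_0-\tfrac12(t^2-1)+\tfrac12(y(s)-t)^2+O(\eta^K).
$$
If $|u-r_0|\leq c\eta$ with $c$ small, we choose $t^2=1+2(u-r_0)$. Then $u_1-r_1=O(\eta^K)$ on a set of $s$ of measure $\gtrsim\eta^{K/2+d-2}$.

Let $f$ be the indicator function of $\{|x'|<C,\ |r-1|<C\eta,\ |u-r|<C\eta^K\}$. We have $\nd f_p^p\lesssim\eta^{K+1}$, while $\Ac_\rho f\gtrsim\eta^{K/2+d-2}$ on a set of measure $\gtrsim\eta^2$. An $L^p$-inequality thus forces $p(K/2+d-2)\geq K-1$. For $p<2$, this fails when $K$ is large.

\subsection{The round sphere at $p=2$}

We prove a). The previous example loses powers of $\eta$, because the radius and the direction vary only in small ranges. To avoid this, we let $z$ record $|s|^2$, and we produce a coefficient $g(z)$ with a pole, although $b$ is a polynomial.

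Let $\varepsilon$ be small and $\eta=\varepsilon^2$. For $2\leq z\leq3$ we put
$$l=\frac\varepsilon z,\qquad g=-\frac{1-l}{2z}.$$

\begin{lem}\label{lem_slab}
There are polynomials $a$ and $b$, with $\deg a=16$ and $m_0\leq600$, such that the following holds. If $x'$ and $s$ are bounded, $2\leq z\leq3$, $|r_0-l|\leq\eta$ and $|r_1-1|\leq3\eta$, then
$$z_1=z-|s|^2+O(\varepsilon^5),\qquad u_1=u+g|s|^2+O(\varepsilon^5),$$
uniformly in $\varepsilon$.
\end{lem}

\begin{proof}
Let $\zeta=\zeta_{6,2}$, which has degree $14$, and let $a=-|x'|^2\zeta(r)$. The formula for $z_1$ follows from (\ref{eq_moments}). The function $z(r)$ is a polynomial in $r$ of degree at most $17$.

We take $b=|x'|^2\lambda(r,z)$ with $\lambda=\lambda_0+\lambda_1$, where
$$
\lambda_0(r,z)=-g\,l^{-3}\zeta(r/l)=\tfrac12z(z-\varepsilon)\,\varepsilon^{-3}\zeta(rz/\varepsilon).
$$
This is a polynomial of degree $16$ in $z$, with coefficients $O(\varepsilon^{-17})$. The correction $\lambda_1$ is the polynomial of degree at most $318$ in $r$ defined by three conditions:
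\begin{itemize}
\item $r^{22}$ divides $\lambda_1$;
\item $(1-r)^{22}$ divides $\lambda$;
\item $\int_0^1r^i\lambda\,dr=0$ for $0\leq i\leq274$.
\end{itemize}
These are $319$ linear equations in $319$ unknowns. The homogeneous system has only the zero solution, since $r^{22}(1-r)^{22}$ is a positive weight. So $\lambda_1$ is obtained from $\lambda_0$ by a fixed linear map acting in $r$. It has degree at most $16$ in $z$, and coefficients $O(\varepsilon^{-17})$. The weighted degree of $b$ is at most $2+318+16\cdot17=592$.

For $i\leq16$, the polynomial $|o+rs|^2z(r)^i$ has degree at most $274$ in $r$. Hence the integral of $|o+rs|^2\lambda(r,z(r))$ over $[0,1]$ vanishes. Its integral between $r_1$ and $1$ is $O(\varepsilon^{-17}\eta^{23})$. Therefore
$$
u_1-u=-\int_0^{r_0}|o+rs|^2\lambda(r,z(r))\,dr+O(\varepsilon^5).
$$
On $[0,r_0]\subset[0,\varepsilon]$ we have $\lambda_1=O(\varepsilon^5)$, $z(r)-z=O(\varepsilon^7)$ and $\partial_z\lambda_0=O(\varepsilon^{-3})$. So we may replace $\lambda(r,z(r))$ by $\lambda_0(r,z)$, with an error $O(\varepsilon^5)$. Between $l$ and $r_0$ we have $\lambda_0=O(\varepsilon^{-3}(\eta/\varepsilon)^6)$, so we may also replace $r_0$ by $l$. By (\ref{eq_moments}), $\int_0^l|o+rs|^2\lambda_0\,dr=-g|s|^2$.
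\end{proof}

For a point $(x',r_0,z,u)$, let $v_*=\frac23(u-r_0-g)$. Consider the set where
$$
|x'|\leq1,\qquad2\leq z\leq3,\qquad|r_0-l|\leq\eta,\qquad|v_*-1+l|\leq\eta .
$$
Its measure is comparable to $\eta^2$. At a point of this set we choose the radius $t$ with $t^2=-v_*^3/(2g)$.

Let $|v|=t$ and $|v_d-v_*|\leq\eta$. Then $|r_1-1|\leq3\eta$ and $1+|s|^2=t^2/v_d^2=z+O(\eta)$. By Lemma~\ref{lem_slab}, $z_1=1+O(\eta)$ and
$$
u_1-r_1=\frac32v_*-\frac{v_*^3}{2v_d^2}-v_d+O(\varepsilon^5)=O\big((v_d-v_*)^2+\varepsilon^5\big).
$$
As in Stein's Euclidean example, we take a function with a logarithmically divergent norm. Let $f=(\varepsilon^5+|u-r|)^{-1/2}$ on the open set
$$
\{|x'|<C,\ |r-1|<C\eta,\ |z-1|<C\eta,\ |u-r|<C\eta^2\},
$$
and $f=0$ elsewhere. Then $\nd f_2^2\lesssim\eta^2\log(1/\varepsilon)$.

Since $v_*/t$ is close to $z^{-1/2}$, the distribution of $v_d$ on the sphere of radius $t$ has a density bounded below near $v_*$. So, on our set of measure comparable to $\eta^2$,
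$$
A_tf\gtrsim\int_0^\eta(\varepsilon^5+w^2)^{-1/2}dw\gtrsim\log(1/\varepsilon).
$$
The $L^2$ norm of the maximal operator for this action is thus at least $c\sqrt{\log(1/\varepsilon)}$, while the step remains at most $600$. Letting $\varepsilon\to0$ completes the proof of Theorem~\ref{thm_counter}.

\begin{thebibliography}{99}

\bibitem{bourgain}
J.~Bourgain.
Averages in the plane over convex curves and maximal operators.
{\em J. Analyse Math.}, 47:69--85, 1986.

\bibitem{calderon}
A.~P. Calder\'on.
Ergodic theory and translation-invariant operators.
{\em Proc. Nat. Acad. Sci. U.S.A.}, 59:349--353, 1968.

\bibitem{carbery_wright}
A.~Carbery and J.~Wright.
Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\Rb^n$.
{\em Math. Res. Lett.}, 8:233--248, 2001.

\bibitem{cluckers_miller}
R.~Cluckers and D.~J. Miller.
Stability under integration of sums of products of real globally subanalytic functions and their logarithms.
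{\em Duke Math. J.}, 156:311--348, 2011.

\bibitem{coifman_weiss}
R.~R. Coifman and G.~Weiss.
{\em Transference methods in analysis}.
CBMS Regional Conference Series 31, American Mathematical Society, 1977.

\bibitem{clr}
G.~Comte, J.-M. Lion and J.-P. Rolin.
Nature log-analytique du volume des sous-analytiques.
{\em Illinois J. Math.}, 44:884--888, 2000.

\bibitem{cowling}
M.~G. Cowling.
On Littlewood--Paley--Stein theory.
{\em Rend. Circ. Mat. Palermo}, suppl.~1:21--55, 1981.

\bibitem{dries_miller}
L.~van den Dries and C.~Miller.
Geometric categories and o-minimal structures.
{\em Duke Math. J.}, 84:497--540, 1996.

\bibitem{fischer}
V.~Fischer.
The spherical maximal function on the free two-step nilpotent Lie group.
{\em Math. Scand.}, 99:99--118, 2006. arXiv:0810.4177.

\bibitem{folland_stein}
G.~B. Folland and E.~M. Stein.
{\em Hardy spaces on homogeneous groups}.
Princeton University Press, 1982.

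\bibitem{glps}
F.~Golse, P.-L. Lions, B.~Perthame and R.~Sentis.
Regularity of the moments of the solution of a transport equation.
{\em J. Funct. Anal.}, 76:110--125, 1988.

\bibitem{lacunary}
A.~Govindan Sheri, J.~Hickman and J.~Wright.
Lacunary maximal functions on homogeneous groups.
arXiv:2305.04700.

\bibitem{hormander}
L.~H\"ormander.
{\em The analysis of linear partial differential operators III}.
Springer, 1985.

\bibitem{jabin}
P.-E. Jabin, H.-Y. Lin and E.~Tadmor.
Commutator method for averaging lemmas.
{\em Anal. PDE}, 15, 2022.

\bibitem{kato}
T.~Kato.
Smooth operators and commutators.
{\em Studia Math.}, 31:535--546, 1968.

\bibitem{li}
W.~Li, M.~Song, Hongqiang Wang and Huiju Wang.
The circular maximal operator on the first Heisenberg group.
arXiv:2612.20391.

\bibitem{liu_yan}
N.~Liu and L.~Yan.
Singular spherical maximal operators on a class of degenerate two-step nilpotent Lie groups.
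arXiv:2207.12725.

\bibitem{muller_seeger}
D.~M\"uller and A.~Seeger.
Singular spherical maximal operators on a class of two step nilpotent Lie groups.
{\em Israel J. Math.}, 141:315--340, 2004.

\bibitem{narayanan}
E.~K. Narayanan and S.~Thangavelu.
An optimal theorem for the spherical maximal operator on the Heisenberg group.
{\em Israel J. Math.}, 144:211--219, 2004.

\bibitem{nevo}
A.~Nevo and S.~Thangavelu.
Pointwise ergodic theorems for radial averages on the Heisenberg group.
{\em Adv. Math.}, 127:307--334, 1997.

\bibitem{ryu_seeger}
J.~Ryu and A.~Seeger.
Spherical maximal functions on two step nilpotent Lie groups.
arXiv:2309.07725.

\bibitem{seeger}
A.~Seeger.
Radon transforms and finite type conditions.
{\em J. Amer. Math. Soc.}, 11:869--897, 1998.

\bibitem{stein}
E.~M. Stein.
Maximal functions. I. Spherical means.
{\em Proc. Nat. Acad. Sci. U.S.A.}, 73:2174--2175, 1976.

\bibitem{tao_wright}
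T.~Tao and J.~Wright.
$L^p$ improving bounds for averages along curves.
{\em J. Amer. Math. Soc.}, 16:605--638, 2003.

\end{thebibliography}

\end{document}
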